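# Quotients and direct factors of Kähler groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the quotient of the fundamental group of a smooth complex projective variety by a central subgroup of order two need not be a Kähler group. More precisely, the class of Kähler groups is stable under quotients by normal subgroups isomorphic to a given finite group $F$ if and only if $F$ has trivial center and $\mathrm{Aut}(F)\to\mathrm{Out}(F)$ splits. We also show that Kähler direct factors cannot be cancelled: there is a non-Kähler group $G$ for which $\mathbb Z^2\times G$ is Kähler. Both results come from one construction. It produces groups which force every compact Kähler manifold realizing them to map meromorphically to a prescribed variety.

Keywords: Kähler group, projective group, group extension, direct factor, ball quotient, von Staudt construction

## Introduction

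A *Kähler group* is the fundamental group of a compact Kähler manifold, and a *projective group* is the fundamental group of a smooth complex projective variety (cf. [ABCKT96]). Both classes contain all finite groups ([Se58]) and are stable under finite direct products and under passage to subgroups of finite index. The group of the Klein bottle shows that they are not stable under passage to overgroups of finite index. This paper deals with two equally basic questions about quotients.

**(Q1)** If $F$ is a finite normal subgroup of a Kähler group $\Gamma$, is $\Gamma/F$ a Kähler group?

**(Q2)** If $H$ and $H\times G$ are Kähler groups, is $G$ a Kähler group?

The hypothesis on $H$ excludes examples such as $\mathbb Z\times\mathbb Z$. As far as we know, neither question has been answered before. One difficulty is that the quotients resemble Kähler groups very closely. For instance, $\Gamma/F$ has the same rational cohomology ring and the same Malcev completion as $\Gamma$. We show that both answers are negative.

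In Section I we attach to each smooth quasi-projective variety $U$ a projective group $\pi(U)$, obtained from $\pi_1(U)$ by killing the fifth powers of the loops at infinity. In Section II we consider a compact Kähler manifold $X$ whose fundamental group is a suitable quotient of $\pi(U)$. The rigidity of a ball quotient of Hirzebruch allows us to transfer certain regular functions on $U$ to meromorphic functions on $X$, in a way that respects prescribed polynomial identities.

Section III contains the main construction (Theorem III.1). Given an affine variety $Y$, we find an open set $U\subseteq Y\times\mathbb C^m$ for which these identities imply the equations of $Y$, while $\pi_1(Y)$ is a direct factor of $\pi_1(U)$ which the transfer does not use. After this factor has been divided out, the group therefore still forces a meromorphic map from $X$ to $Y$.

In Section IV we apply this to (Q1). Every non-split extension of finite groups with kernel $F$ yields a projective group $\Gamma\trianglerighteq F$ for which $\Gamma/F$ is not Kähler (Theorem IV.1). This gives a complete classification: (Q1) has a positive answer for $F$ if and only if $Z(F)$ is trivial and $\mathrm{Aut}(F)\to\mathrm{Out}(F)$ splits (Corollary IV.2).

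In Section V we turn to (Q2). For every aspherical projective manifold $T$ of dimension at least two defined over $\mathbb Q$, we obtain a non-Kähler group $G$ with $\pi_1(T)\times G$ projective (Theorem V.1). It follows that (Q2) fails for $\mathbb Z^2$ and for all closed orientable hyperbolic surface groups, and that the quotient of a projective group by its center need not be Kähler. Two known auxiliary results are proved in the appendices.

Earlier work on finite kernels goes in the opposite direction: finite central extensions of projective groups occur as fundamental groups of branched coverings ([CK92], [PT95]). Restrictions on direct factors of Kähler groups go back to Johnson and Rees ([JR87]), and Kähler groups with abelian or surface normal subgroups are studied in [BZ16] and [Ni21]. For the relation between Kähler and projective groups, which plays no role here, see [JL26].

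Several of our tools are adapted from other contexts. Von Staudt's encoding of equations was applied to fundamental groups of varieties by Kapovich and Millson ([KM98]). Recovering functions from a fundamental group is the theme of birational anabelian geometry ([BT08]). Lemma II.5 is in the spirit of the register programs of [BC92], and the splitting of coordinates into summands in Section III is the additive secret sharing used for private circuits ([ISW03]).

The quotients in Section IV have projective subgroups of finite index. We do not know whether the quotient of a Kähler group by a finite normal subgroup always has a Kähler subgroup of finite index, nor whether the groups $G$ of Section V have one.

## I. Orbifold groups and towers

In this section we introduce the groups $\pi(U)$ and prove two topological lemmas. Varieties are complex and irreducible, and manifolds are connected. We suppress base points where possible.

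We use the Lefschetz theorem in the following form ([GM88, Part II, 1.2 and 5.1]). Let $O\subseteq\mathbb P^n$ be smooth and locally closed, and let $H$ be a general hyperplane. If $\dim O\ge2$, then $O\cap H$ is connected and $\pi_1(O\cap H)\to\pi_1(O)$ is surjective. If $\dim O\geq 3$, this map is bijective.

### The groups $\pi(U)$

**Definition I.1.** Let $U$ be a smooth quasi-projective variety. A holomorphic map from a punctured disc to $U$ which is meromorphic at the puncture defines a conjugacy class in $\pi_1(U)$. We call the elements of these classes *peripheral*. We write $\pi(U)$ for the quotient of $\pi_1(U)$ by the subgroup generated by their fifth powers. Morphisms preserve peripheral elements, so that $\pi$ is a functor. If $U$ is projective, then $\pi(U)=\pi_1(U)$.

Let $\hat U\to U$ be the Galois covering with group $\pi(U)$. If a finite group $K$ acts faithfully on $U$, the lifts of its elements to $\hat U$ form an extension
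$$1\to\pi(U)\to\pi(U,K)\to K\to1,$$
which is functorial for $K$-equivariant morphisms. ∎

**Remark I.2.** Let $\overline U$ be a smooth projective compactification whose boundary is a divisor with simple normal crossings. The meridians of the boundary components are peripheral, and every peripheral element is a product of commuting meridians. Hence $\pi(U)$ is the fundamental group of the orbifold $\mathcal U$ with underlying space $\overline U$ and order $5$ along each boundary component (cf. [EF21] for such orbifolds).

If a morphism $U\to V$ extends to such compactifications, it defines an orbifold map $\mathcal U\to\mathcal V$. Indeed, the pullback of a local equation of a boundary component of $\overline V$ has a fifth root in the charts of $\mathcal U$.

By Proposition A.1, all the groups $\pi(U,K)$ are projective. ∎

### Towers

**Definition I.3.** Let $Y^\circ$ be a smooth affine variety and $Y_*\subseteq Y^\circ$ a smooth closed subvariety. For $B\subseteq Y^\circ\times\mathbb C^m$ we put $B_*:=B\cap(Y_*\times\mathbb C^m)$. We define *towers over $(Y^\circ,Y_*)$* recursively.

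First, $Y^\circ$ is a tower. Next, let $B$ be a tower and let $s_1,\dots,s_r$, $r\ge0$, be regular functions on $B$ such that

**(T)** the restrictions $s_j|_{B_*}$ are pairwise distinct functions which do not depend on the $Y_*$-coordinate.

Then
$$B':=\{(b,u)\in B\times\mathbb C: u\neq s_j(b)\text{ for all }j\}$$
is a tower. We say that $B'$ arises by *adjoining $u$ and removing $s_1,\dots,s_r$*.

By induction, every tower $B$ is affine, and $B_*=Y_*\times\Omega$ for a non-empty Zariski open set $\Omega\subseteq\mathbb C^m$. ∎

**Lemma I.4.** *Let $B$ be a tower, $p\colon B\to Y^\circ$ the projection and $y\in Y_*$.*

(1) *The map $p$ has a continuous section $\sigma$ whose $\mathbb C^m$-component is constant on $Y_*$.*

(2) *The kernel of $p_*\colon\pi_1(B)\to\pi_1(Y^\circ)$ is the image of $\pi_1(\{y\}\times\Omega)$.*

**Proof.** We show that both assertions pass from $B$ to $B'$. The projection $B'\to B$ has the continuous section
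$$\tau(b):=\Big(b,\,1+\sum_j|s_j(b)|\Big),$$
whose last coordinate does not depend on the $Y_*$-coordinate for $b\in B_*$. This gives (1).

Let $B^\sharp\subseteq B$ be the Zariski open set where the values $s_j(b)$ are pairwise distinct. By (T), it contains a point $b\in\{y\}\times\Omega$. Over $B^\sharp$ the map $B'\to B$ is a fiber bundle with the section $\tau$. Its total space is Zariski open in $B'$, so that its fundamental group surjects onto $\pi_1(B')$. Therefore $\pi_1(B')=L\cdot\tau_*\pi_1(B)$, where $L$ is the image of the fundamental group of the fiber over $b$. It follows that $L$ is the kernel of $\pi_1(B')\to\pi_1(B)$.

This fiber lies in $\{y\}\times\Omega'$, and $\Omega'\to\Omega$ has a section. Hence the image of $\pi_1(\{y\}\times\Omega')$ contains $L$ and maps onto the image of $\pi_1(\{y\}\times\Omega)$. This proves (2) for $B'$. ∎

**Definition I.5.** A non-constant regular function $t$ on a smooth affine variety $Y$ is called *full* if, for all but finitely many $c\in\mathbb C$, the fiber $Y_c:=t^{-1}(c)$ is connected and $\pi_1(Y_c)\to\pi_1(Y)$ is surjective. By [Ve76], $t$ is a submersion and a topological fiber bundle over the complement of some finite set $\Xi\subseteq\mathbb C$. ∎

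**Lemma I.6.** *Let $t$ be full, let $0,1,c$ be distinct points outside $\Xi$, and put $Y^\circ:=Y\setminus t^{-1}\{0,1\}$. Then $\pi_1(Y^\circ)=A\times\Phi$, where $A$ is the image of $\pi_1(Y_c)$ and $\Phi$ is the kernel of $\pi_1(Y^\circ)\to\pi_1(Y)$.*

**Proof.** Choose closed topological discs $D,D_0,D_1$ whose interiors contain $\Xi$, $0$ and $1$, respectively, and any two of which meet exactly in $c$. The deformation retractions of $\mathbb C$ onto $D$ and of $\mathbb C\setminus\{0,1\}$ onto $D\cup\partial D_0\cup\partial D_1$ lift to $Y$ and $Y^\circ$. Since $t$ is a trivial bundle over $D_0$ and $D_1$, van Kampen's Theorem identifies $\pi_1(Y^\circ)$ with the pushout of
$$\pi_1(Y)\longleftarrow\pi_1(Y_c)\longrightarrow\pi_1(Y_c)\times\Phi .$$
Here $\Phi$ is freely generated by two loops which are contractible in $Y$. The left arrow is surjective, so that the pushout is $\pi_1(Y)\times\Phi$. ∎

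## II. Functions determined by the fundamental group

In this section we transfer functions, and identities between them, from $U$ to compact Kähler manifolds.

### Two lattices

We consider the moduli spaces of four and of five points on $\mathbb P^1$ in the form
$$M_4:=\mathbb C\setminus\{0,1\},\qquad M_5:=\{(x,y)\in\mathbb C^2: x,y,xy\in M_4\}.$$
Put $\overline M_4:=\mathbb P^1$, and let $\overline M_5$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ in $(0,\infty)$, $(1,1)$ and $(\infty,0)$. The boundary of $\overline M_5$ consists of ten curves with normal crossings, and $x,y,xy$ extend to morphisms $\overline M_5\to\mathbb P^1$.

The triangle group $\Delta:=\pi(M_4)$ of type $(5,5,5)$ acts on the unit disc $\mathbb D$, and the quotient is the orbifold of Remark I.2 on $\overline M_4$. We need three further known results.

**(R1)** The universal covering of the orbifold of Remark I.2 on $\overline M_5$ is the unit ball $\mathbb B\subseteq\mathbb C^2$. Thus $\Pi:=\pi(M_5)$ is a cocompact lattice in $\mathrm{PU}(2,1)$. This is Hirzebruch's complete quadrilateral with exponent $5$ ([Hi83]; see also [DM86], [EF21, §2]).

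**(R2)** Let $X$ be a compact Riemannian manifold and $\rho\colon\pi_1(X)\to\mathrm{PU}(2,1)$ a homomorphism with Zariski dense image. Then there is a $\rho$-equivariant harmonic map $\tilde X\to\mathbb B$ ([Co88]).

**(R3)** A harmonic map from a compact Kähler manifold to a compact manifold covered by $\mathbb B$ is holomorphic, is antiholomorphic, or factors through a circle or a compact Riemann surface ([Si80], [CT89, §7]).

We also recall that the image of the fundamental group under a dominant morphism of smooth varieties has finite index.

**Definition II.1.** Let $U$ be a smooth affine variety and $W\subseteq U$ a smooth closed subvariety. A morphism $f\colon U\to M_i$, $i=4,5$, is called *admissible* if it is dominant and constant on $W$. A normal subgroup $N$ of $\pi(U)$ is called *negligible* if $f_*(N)$ is trivial for all admissible $f$.

The image of $\pi(W)$ is negligible if it is normal. Central subgroups are negligible as well, because subgroups of finite index in $\Delta$ and $\Pi$ have trivial center. Products of negligible subgroups are negligible.

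For the rest of this section we fix a negligible subgroup $N$ and a compact Kähler manifold $X$ with $\pi_1(X)=\pi(U)/N$. Each admissible $f$ then defines a homomorphism $\rho_f\colon\pi_1(X)\to\pi(M_i)$, up to conjugation, whose image has finite index. A *realization* of $f$ is a map $X\to\overline M_i$ induced by a $\rho_f$-equivariant map from $\tilde X$ to $\mathbb D$, resp. $\mathbb B$, which is holomorphic or antiholomorphic. ∎

**Lemma II.2.**

(1) *An admissible $f\colon U\to M_4$ has at most one realization, and no realization is constant.*

(2) *Every admissible $f\colon U\to M_5$ has a realization.*

**Proof.** (1) The image of $\rho_f$ has no fixed point in $\mathbb D$. Hence equivariant holomorphic or antiholomorphic maps $h_1,h_2\colon\tilde X\to\mathbb D$ are non-constant, and have real rank two somewhere. They are harmonic because $X$ is Kähler, so that Hartman's uniqueness argument applies ([Ha67]). The function $d(h_1,h_2)$ descends to a subharmonic function on $X$ and is therefore constant. If the constant were non-zero, negative curvature would force $h_1$ to have rank at most one everywhere. Thus $h_1=h_2$.

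(2) Choose $\overline U$ as in Remark I.2 such that $f$ extends to a morphism $\overline U\to\overline M_5$. This is a surjective morphism of projective manifolds, so that the map
$$H^2(\Pi,\mathbb R)=H^2(\overline M_5,\mathbb R)\longrightarrow H^2(\overline U,\mathbb R)=H^2(\mathcal U,\mathbb R)$$
is injective. By Remark I.2 and (R1), it factors through $H^2(\pi(U),\mathbb R)$, and hence through $H^2(\pi_1(X),\mathbb R)$. The latter space injects into $H^2(X,\mathbb R)$. We conclude that $\rho_f$ induces an injection of $H^2(\Pi,\mathbb R)\cong\mathbb R^5$ into $H^2(X,\mathbb R)$.

Let $h\colon\tilde X\to\mathbb B$ be the harmonic map from (R2), and let $\Pi'\le\Pi$ be torsion-free of finite index. Then $h$ induces a harmonic map $h'\colon X'\to\mathbb B/\Pi'$ on a finite covering $X'$ of $X$. Since $H^2(X,\mathbb R)$ injects into $H^2(X',\mathbb R)$, the map induced by $h'$ on $H^2$ has rank at least $5$. So $h'$ factors neither through a circle nor through a Riemann surface, and (R3) applies. ∎

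If $f\colon U\to M_4$ is admissible and has a realization, then exactly one of this realization and its complex conjugate is holomorphic. We denote it by $\varphi(f)$. It is a non-constant element of the field $\mathcal M(X)$ of meromorphic functions on $X$.

**Lemma II.3.**

(1) *If $\varphi(f)$ is defined, then so is $\varphi(1-f)$, and $\varphi(1-f)=1-\varphi(f)$.*

(2) *If $(f,g)\colon U\to M_5$ is admissible, then $\varphi(f)$, $\varphi(g)$ and $\varphi(fg)$ are defined, and $\varphi(fg)=\varphi(f)\varphi(g)$.*

**Proof.** By Remark I.2, the morphisms $1-x\colon M_4\to M_4$ and $x,y,xy\colon M_5\to M_4$ lift to equivariant holomorphic maps $\mathbb D\to\mathbb D$, resp. $\mathbb B\to\mathbb D$. Hence composition with them takes realizations to realizations. This proves (1).

For (2) we compose a realization of $(f,g)$ with $x$, $y$ and $xy$. The three resulting maps are all holomorphic or all antiholomorphic. They are non-constant by Lemma II.2(1), and the third is the product of the first two wherever these are finite. ∎

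**Lemma II.4.** *Suppose that a finite group $K$ acts faithfully on $U$ and preserves $W$, and that $N$ is normal in $\pi(U,K)$. Suppose further that $X$ is the $K$-covering of a compact Kähler manifold $X_0$ with $\pi_1(X_0)=\pi(U,K)/N$. If $\varphi(f)$ is defined, then $\varphi(f\circ k)=\varphi(f)\circ k$ for all $k\in K$.*

**Proof.** An element $\gamma\in\pi(U,K)$ above $k$ acts holomorphically on $\hat U$ and on $\tilde X$, covering the action of $k$ on $U$ and on $X$. Let $\hat f\colon\hat U\to\mathbb D$ be a lift of $f$, equivariant with respect to $\rho_f$. Then $\hat f\circ\gamma$ is a lift of $f\circ k$, so that $\rho_{f\circ k}$ is represented by $\delta\mapsto\rho_f(\gamma\delta\gamma^{-1})$. If $h\colon\tilde X\to\mathbb D$ is $\rho_f$-equivariant, then $h\circ\gamma$ is equivariant for this homomorphism. ∎

### Polynomial identities

For $n\geq1$ let $R$ be the ring obtained from $\mathbb Z[\xi_1,\dots,\xi_n]$ by inverting all $\xi_i$ and $1-\xi_i$. Let $u$ be a further variable.

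**Lemma II.5.** *For each $P\in\mathbb Z[\xi_1,\dots,\xi_n]$ there is a sequence $\ell_0=u,\ \ell_1,\dots,\ \ell_q=u+P$ in $R^\times u+R$, each step of which has one of the forms*
$$\ell_{j+1}=1-\ell_j\qquad\text{or}\qquad\ell_{j+1}=\zeta^{\pm1}\ell_j,\quad\zeta\in\{\xi_i,\,1-\xi_i: 1\le i\le n\},$$
*and in which every $\xi_i$ occurs as a multiplier $\zeta$.*

**Proof.** The steps generate a group of affine transformations. For each product $m$ of multipliers, this group contains the map $\ell\mapsto m(1-m^{-1}\ell)=m-\ell$. It therefore contains the translations by all differences $m-m'$ of such products. In view of
$$m=(m-m\xi_1)+\big(m-m(1-\xi_1)\big),$$
it contains the translation by every monomial, and hence the translation by $P$. For the last requirement we insert multiplications by $\xi_i$ and $\xi_i^{-1}$. ∎

We fix such a sequence for every $P$. We write $\Sigma(P)\subseteq R$ for the finite set obtained by solving each of the equations $\ell_j=0$ and $\ell_j=1$ for $u$.

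**Proposition II.6.** *Let $f=(f_1,\dots,f_n)$ be a tuple of admissible morphisms $U\to M_4$ with $P(f)=0$. Suppose that there is a regular function $u$ on $U$ which is constant on $W$ and transcendental over $\mathbb C(f)$, and for which none of the functions $u-s(f)$, $s\in\Sigma(P)$, has a zero. Then all $\varphi(f_i)$ are defined, and*
$$P(\varphi(f_1),\dots,\varphi(f_n))=0.$$

**Proof.** The functions $g_j:=\ell_j(f,u)$ omit the values $0$ and $1$, are constant on $W$, and are transcendental over $\mathbb C(f)$. If $g_{j+1}=\zeta(f)g_j$, then $(\zeta(f),g_j)$ is an admissible morphism to $M_5$. If $g_{j+1}=\zeta(f)^{-1}g_j$, the same holds for $(\zeta(f),g_{j+1})$.

Lemma II.3 now shows that all $\varphi(f_i)$ and $\varphi(g_j)$ are defined, and by induction that $\varphi(g_j)=\ell_j(\varphi(f),\varphi(u))$. Since $g_q=u$, we arrive at $\varphi(u)=\varphi(u)+P(\varphi(f))$. ∎

## III. The main construction

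In this section we arrange for Proposition II.6 to yield the equations of a variety $Y$, while $\pi_1(Y)$ splits off as a direct factor. The idea is to break the equations into identities so short that each of them behaves on one fiber of $t$ just as it does on the whole space.

**Theorem III.1.** *Let $Y$ be a smooth affine variety with a faithful action of a finite group $K$ and a full $K$-invariant function $t$, all defined over $\mathbb Q$. For all but finitely many $c\in\mathbb Z$ there exist a linear action of $K$ on some $\mathbb C^m$, an invariant affine open set $U\subseteq Y\times\mathbb C^m$, and a fixed point $a\in\mathbb C^m$ with $W:=Y_c\times\{a\}\subseteq U$, such that the following assertions hold.*

(1) *We have $\pi_1(U)=A\times G_0$, where $A$ is the image of $\pi_1(W)$ and $G_0$ is the kernel of the surjection $\pi_1(U)\to\pi_1(Y)$. The group $G_0$ is generated by peripheral elements.*

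(2) *Let $N\le\pi(U)$ be negligible and normal in $\pi(U,K)$. Let $X_0$ be a compact Kähler manifold with $\pi_1(X_0)=\pi(U,K)/N$, and let $X$ be its $K$-covering. Then there is a $K$-equivariant homomorphism of $\mathbb C$-algebras $\psi\colon\mathbb C[Y]\to\mathcal M(X)$ for which $\psi(t)$ is not constant.*

**Proof.** *Step 1: The choice of $c$.* After adding an integer to $t$, we may assume that $0,1\notin\Xi$. Put
$$P_*:=\xi_1-\xi_2-\xi_3+\xi_4-\xi_5 .$$
Eliminating $\xi_1$ from the elements of $\Sigma(P_*)$ by means of $P_*=0$, we obtain finitely many rational functions of $\xi_2,\dots,\xi_5$. We take any integer $c\notin\Xi\cup\{0,1\}$ for which distinct functions in this set remain distinct under the substitution $\xi_5=c$. This excludes only finitely many integers.

We shall construct $U$ as a tower over $(Y^\circ,Y_c)$, where $Y^\circ=Y\setminus t^{-1}\{0,1\}$.

*Step 2: The equations.* Let $y_1,\dots,y_n$ be generators of $\mathbb Q[Y]$ which are permuted by $K$, and put
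$$z_0:=t-c,\qquad z_i:=(t-c)y_i\quad(1\le i\le n).$$
These functions vanish on $Y_c$, and $\mathbb Q[Y]\subseteq\mathbb Q[z_0,\dots,z_n,z_0^{-1}]$. Choose finitely many integral polynomials $P_\alpha$, of degree at most $d$ for some $d\geq1$, which generate the ideal of relations between the $z_i$ over $\mathbb Q$. Put $e:=d+2$.

Every function removed below is a rational expression in $t$, the $z_i$ and the variables adjoined earlier. Over $Y_c$ it therefore does not depend on the $Y_c$-coordinate. So only the distinctness in condition (T) has to be checked.

*Step 3: Shares.* For each $i$ we adjoin variables $x_{i1},\dots,x_{i,e-1}$, and we define $x_{ie}$ by
$$x_{i1}+\dots+x_{ie}=z_i .$$
We call the functions $x_{ij}$, $1\le j\le e$, the *shares*. For $j\le e-2$ we remove $0$ and $1$. For $j=e-1$ we remove
$$0,\qquad1,\qquad z_i-\sum_{j\le e-2}x_{ij},\qquad z_i-1-\sum_{j\le e-2}x_{ij}.$$
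Condition (T) holds because $e\geq3$. All shares now omit the values $0$ and $1$.

Over $Y_c$ the only relations between the shares are $\sum_jx_{ij}=0$. In particular, any $d$ of them are algebraically independent there.

Consider the following finite list $\mathcal P$ of valid identities:
$$P_\alpha\Big(\sum_jx_{0j},\dots,\sum_jx_{nj}\Big)=0,\qquad t-c-\sum_jx_{0j}=0,\qquad x_{ij}-x_{ij}=0. \tag{3.1}$$
The identities of the third type only serve to make every share occur. We write each identity as
$$m_1+\dots+m_p=0,\qquad p\ge2, \tag{3.2}$$
where each term $m_l$ is either $t$ or an integer multiple of a monomial of degree at most $d$ in the shares.

The group $K$ permutes the shares through their first index. We carry out Steps 4 and 5 once for each pair in $\mathcal P\times K$, applying them to the corresponding translate of the identity and using new variables each time.

*Step 4: Partial sums.* Given (3.2), we adjoin a variable $w$ and remove nothing. Put $S_l:=w+m_1+\dots+m_l$. For $l=1,\dots,p$ we then adjoin a variable $v_l$ and remove
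$$0,\qquad 1,\qquad -S_l,\qquad 1-S_l.$$
Condition (T) holds because $S_l$ depends on $w$.

The functions $v_l$ and $r_l:=v_l+S_l$ omit $0$ and $1$. Put $v_0:=v_p$ and $r_0:=r_p$. As $S_p=w$, we have
$$r_l-v_l-r_{l-1}+v_{l-1}-m_l=0\qquad(l=1,\dots,p). \tag{3.3}$$

*Step 5: The short identities.* Fix $l$. Write (3.3) as $P(f)=0$, where the tuple $f$ consists of $r_l,v_l,r_{l-1},v_{l-1}$, followed by $t$ if $m_l=t$, and by the shares occurring in $m_l$ otherwise. We adjoin a variable $u_l$ and remove the functions $s(f)$, $s\in\Sigma(P)$, listing each function only once.

To verify (T), we have to show that two of these functions which agree over $Y_c$ agree everywhere. Eliminating $r_l$ by (3.3), we write $s(f)=\tilde s(f')$. Here $f'$ is the tuple $f$ without $r_l$, and $\tilde s$ is a rational function whose denominator vanishes at no value of $f'$. Suppose that $\tilde s_1(f')=\tilde s_2(f')$ over $Y_c$.

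If $m_l\ne t$, then the entries of $f'$ are algebraically independent over $Y_c$. Indeed, at most $d$ shares occur, and $w,v_l,v_{l-1}$ are three further coordinates. Hence $\tilde s_1=\tilde s_2$.

If $m_l=t$, then $P=P_*$. The independence of $v_l,r_{l-1},v_{l-1}$ shows that $\tilde s_1$ and $\tilde s_2$ agree for $\xi_5=c$, and Step 1 gives $\tilde s_1=\tilde s_2$.

This completes the construction of the tower $U$.

*Step 6: The action and the fixed point.* The group $K$ permutes the variables of Step 3, and it permutes the blocks of variables indexed by $\mathcal P\times K$. It thereby permutes the removed hypersurfaces, so that $U$ is invariant.

Choose $c_1,\dots,c_e\in M_4$ with sum $0$, and give $x_{ij}$ the value $c_j$ for all $i$. Over $Y_c$, every term $m_l$ then has the same value as its $K$-translates. In each block indexed by an element of $\mathcal P\times\{1\}$ we choose values of the variables one after the other, avoiding the finitely many removed values. We use the same values in the translated blocks. This defines a fixed point $a$ with $Y_c\times\{a\}\subseteq U$.

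*Step 7: Proof of (1).* We have $U_*=Y_c\times\Omega$ with $\Omega$ connected. The assertion therefore does not depend on the point $a\in\Omega$, and for its proof we may assume that $W=\sigma(Y_c)$, with $\sigma$ as in Lemma I.4.

Write $\pi_1(Y^\circ)=A'\times\Phi$ as in Lemma I.6. Then $A=\sigma_*(A')$. This group commutes with $\sigma_*(\Phi)$. It also commutes with the image of $\pi_1(\Omega)$, which is the kernel of $\pi_1(U)\to\pi_1(Y^\circ)$ by Lemma I.4. These two groups generate $G_0$, and $A$ maps isomorphically onto $\pi_1(Y)$. Hence $\pi_1(U)=A\times G_0$.

Finally, $G_0$ is the kernel of $\pi_1(U)\to\pi_1(Y\times\mathbb C^m)$. It is thus generated by meridians of the removed hypersurfaces.

*Step 8: Proof of (2).* The functions $t,x_{ij},v_l,r_l,u_l$ are non-constant on $U$ and constant on $W$. By Step 5, Proposition II.6 applies to each identity (3.3). Hence $\varphi(t)$ and all $\varphi(x_{ij})$, $\varphi(v_l)$, $\varphi(r_l)$ are defined, and they satisfy (3.3).

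When we sum over $l$, the functions $\varphi(v_l)$ and $\varphi(r_l)$ cancel. Therefore $\varphi(t)$ and the $\varphi(x_{ij})$ satisfy (3.1). Thus
$$\psi(z_i):=\sum_j\varphi(x_{ij})$$
defines a homomorphism $\mathbb Q[z_0,\dots,z_n]\to\mathcal M(X)$, and $\psi(z_0)=\varphi(t)-c$ is not constant. In particular $\psi(z_0)\neq0$, so that $\psi$ extends to $\mathbb Q[Y]$, and then linearly to $\mathbb C[Y]$. It is equivariant by Lemma II.4. ∎

## IV. Finite normal subgroups

In this section we answer (Q1) for every finite group $F$.

**Theorem IV.1.** *Let $1\to F\to E\to K\to1$ be a non-split extension of finite groups. Then there is a group $G$ with an action of $K$ such that $\Gamma:=G\rtimes E$ is projective, whereas $\Gamma/F=G\rtimes K$ is not a Kähler group.*

**Proof.** By the construction of Godeaux and Serre ([Se58]), $E$ acts freely on a simply connected smooth projective surface $\tilde T$. One takes the inverse image of a general two-dimensional linear section of $\mathbb P(\mathbb C[E]^3)/E$, so that $\tilde T$ and the action can be defined over $\mathbb Q$. Put $T:=\tilde T/F$. Then $K$ acts freely on $T$, and
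$$\pi_1(T)=F,\qquad \pi(T,K)=\pi_1(T/K)=E.$$

By Jouanolou's Lemma ([Jo73]), there is an affine variety $J$ over $\mathbb Q$ which is a bundle of affine spaces over $T/K$. Let
$$Y:=(J\times_{T/K}T)\times\mathbb C,$$
and let $t$ be the last coordinate. Then $Y$ is smooth and affine, and $t$ is full. The equivariant projections $Y\to T$ and $Y_c\to T$ are homotopy equivalences.

We take $U$ and $W$ from Theorem III.1 and put $\Gamma:=\pi(U,K)$. This group is projective by Proposition A.1. The equivariant morphisms $W\to U\to T$ induce homomorphisms
$$\pi(W,K)\to\Gamma\to E$$
whose composition is an isomorphism. Hence $\Gamma=G\rtimes E$, where $G\le\pi(U)$ is the kernel of the second map.

The subgroup $F$ of this copy of $E$ is the image of $\pi(W)$. It is normal in $\pi(U)$ by Theorem III.1(1), and it is normalized by $E$. So it is normal in $\Gamma$, it centralizes $G$, and it is negligible. In particular $\Gamma/F=G\rtimes K$.

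Suppose that $G\rtimes K=\pi_1(X_0)$ for a compact Kähler manifold $X_0$, and let $X$ be its $K$-covering. Theorem III.1(2), followed by the projection $Y\to T$, yields a $K$-equivariant meromorphic map from $X$ to $T$. Since $T$ is projective, this map is holomorphic outside an invariant analytic set of codimension at least two. Removing such a set does not change fundamental groups. Passing to the quotients by $K$, we therefore obtain a homomorphism
$$G\rtimes K=\pi_1(X_0)\longrightarrow\pi_1(T/K)=E$$
which commutes with the projections to $K$. Its restriction to $K$ splits $E\to K$, a contradiction. ∎

**Corollary IV.2.** *For a finite group $F$ the following are equivalent.*

(1) *Every quotient of a Kähler group by a normal subgroup isomorphic to $F$ is Kähler.*

(2) *Every quotient of a projective group by a normal subgroup isomorphic to $F$ is projective.*

(3) *The center of $F$ is trivial, and $\mathrm{Aut}(F)\to\mathrm{Out}(F)$ splits.*

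**Proof.** If (3) holds, then every extension $\Gamma$ with kernel $F$ splits by Lemma B.1. So $\Gamma/F$ is isomorphic to a subgroup of finite index in $\Gamma$, which gives (1) and (2). If (3) fails, then Lemma B.1 and Theorem IV.1 show that both (1) and (2) fail. ∎

**Examples IV.3.** (a) For $E=\mathbb Z/4$ and $F=\mathbb Z/2$ we obtain a projective group $G$ with an involutive automorphism such that $G\rtimes\mathbb Z/4$ is projective and $G\rtimes\mathbb Z/2$ is not Kähler. The second group is the quotient of the first by a central subgroup of order two.

(b) The answer to (Q1) is positive for the alternating group $A_5$. It is negative for $A_6$, whose automorphism group does not split over it, and for every non-trivial finite nilpotent group. ∎

## V. Direct factors

We now apply Theorem III.1 with trivial $K$ to answer (Q2).

**Theorem V.1.** *Let $T$ be an aspherical smooth projective variety of dimension at least two, defined over $\mathbb Q$. Then there is a group $G$, generated by elements of order five, such that $\pi_1(T)\times G$ is projective, whereas neither $G$ nor $G/Z(G)$ is a Kähler group.*

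**Proof.** Let $L$ be a very ample line bundle defined over $\mathbb Q$, and embed $T$ into $\mathbb P^n$ by $L^5$. Choose general linear forms $\lambda_0,\lambda_1$ with rational coefficients, and put
$$D:=T\cap\{\lambda_0=0\},\qquad Y:=T\setminus D,\qquad t:=\lambda_1/\lambda_0 .$$
By the Lefschetz theorem, $t$ is full.

We first compute $\pi(Y)$. The variety $Y$ is isomorphic to the general hyperplane section $\{\lambda_0=1\}$ of the punctured affine cone over $T$. This cone is the $\mathbb C^\times$-bundle of $L^{-5}$ and has dimension at least three. By the Lefschetz theorem and the asphericity of $T$, the group $\pi_1(Y)$ is thus a central extension of $\pi_1(T)$ by $\mathbb Z$ with class $\pm5c_1(L)$. The kernel is generated by the meridian $\mu$ of $D$. The class vanishes modulo $5$, so that
$$\pi(Y)=\pi_1(Y)/\langle\mu^5\rangle\cong\pi_1(T)\times\mathbb Z/5 .$$

Take $U$, $W$ and $A\cong\pi_1(Y)$ from Theorem III.1, and let $\overline A$ be the image of $A$ in $\pi(U)$. The closure of $Y_c$ meets $D$ transversally. Hence the element of $A$ corresponding to $\mu$ is the image of a peripheral element of $\pi_1(W)$, and its fifth power is trivial in $\pi(U)$. It follows that $\pi(U)\to\pi(Y)$ maps the normal subgroup $\overline A$ isomorphically onto $\pi(Y)$. If $G$ denotes the kernel of this map, then
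$$\pi(U)=\overline A\times G\cong\pi_1(T)\times\mathbb Z/5\times G .$$
This group is projective, and so is its subgroup $\pi_1(T)\times G$ of index five. As $G\cong\pi(U)/\overline A$ is a quotient of $G_0$, it is generated by elements of order five.

Suppose that $G$ or $G/Z(G)$ is the fundamental group of a compact Kähler manifold $X$. The subgroups $\overline A$ and $\overline A\times Z(G)$ are negligible. So Theorem III.1(2) provides a meromorphic map from $X$ to $T$, which is not constant because $\psi(t)$ is not. Resolving it by blow-ups, we obtain a non-constant holomorphic map $h\colon X'\to T$, where $X'$ is a compact Kähler manifold with $\pi_1(X')=\pi_1(X)$.

This group is generated by torsion elements, while $\pi_1(T)$ is torsion-free. Hence $h$ is trivial on fundamental groups, and therefore homotopic to a constant map. But a non-constant holomorphic map between compact Kähler manifolds pulls a Kähler class back to a non-zero class. This is a contradiction. ∎

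**Corollary V.2.** *Let $H$ be the fundamental group of a closed orientable surface of genus $g\ge1$, for instance $H=\mathbb Z^2$. Then there is a non-Kähler group $G$ for which $H\times G$ is a Kähler group.*

**Proof.** Apply Theorem V.1 to the square of a curve of genus $g$ defined over $\mathbb Q$. We obtain a non-Kähler group $G_1$ for which $H\times H\times G_1$ is Kähler. If $H\times G_1$ is Kähler, we take $G:=G_1$. Otherwise we take $G:=H\times G_1$. ∎

**Corollary V.3.** *There is a projective group $\Gamma$ for which $\Gamma/Z(\Gamma)$ is not a Kähler group.*

**Proof.** Apply Theorem V.1 to an abelian surface over $\mathbb Q$, and put $\Gamma:=\mathbb Z^4\times G$. Then $\Gamma/Z(\Gamma)\cong G/Z(G)$. ∎

## Appendix A. Projectivity of orbifold groups

It is known that fundamental groups of projective orbifolds are projective. We recall the argument, a variant of the construction in [Se58] which we believe is due to Kollár.

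**Proposition A.1.** *If a finite group $K$ acts faithfully on a smooth quasi-projective variety $U$, then $\pi(U,K)$ is a projective group.*

**Proof.** By equivariant resolution we may assume that $K$ acts on the compactification $\overline U$ of Remark I.2. Then $\mathcal X:=[\mathcal U/K]$ is a smooth proper Deligne–Mumford stack with fundamental group $\pi(U,K)$ and projective coarse space $\overline U/K$. Its generic stabilizer is trivial, so that all stabilizers act faithfully on the tangent spaces.

Let $\mathcal Q\to\mathcal X$ be the projective bundle of $\mathcal O^{\oplus3}\oplus(T\mathcal X)^{\oplus3}$. Its fibers are simply connected, so that $\pi_1(\mathcal Q)=\pi_1(\mathcal X)$. Its coarse space $Q$ is projective, because a power of $\mathcal O(1)$ descends to a line bundle which is relatively ample over $\overline U/K$.

Each eigenspace of a non-trivial element of a stabilizer has codimension at least three in the fiber of the vector bundle. Hence the points of $\mathcal Q$ with trivial stabilizer form a smooth open set $O\subseteq Q$ whose complement has codimension at least three, and $\pi_1(O)=\pi_1(\mathcal Q)$. A general two-dimensional linear section of $Q$ is a smooth projective surface contained in $O$. By the Lefschetz theorem its fundamental group is $\pi_1(O)$. ∎

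## Appendix B. Finite kernels for which all extensions split

The following consequence of the theory of non-abelian extensions ([EML47]) is due to Rose ([Ro71]).

**Lemma B.1.** *Let $F$ be a finite group. If $Z(F)$ is trivial and $\mathrm{Aut}(F)\to\mathrm{Out}(F)$ splits, then every extension with kernel $F$ splits. Otherwise there is a non-split extension of finite groups with kernel $F$.*

**Proof.** Suppose that $Z(F)$ is trivial, so that $F\cong\mathrm{Inn}(F)$. If $C$ is a complement of $\mathrm{Inn}(F)$ in $\mathrm{Aut}(F)$ and $F\trianglelefteq\Gamma$, then the inverse image of $C$ under the conjugation action $\Gamma\to\mathrm{Aut}(F)$ is a complement of $F$ in $\Gamma$. If there is no such $C$, then $\mathrm{Aut}(F)$ itself is a non-split extension with kernel $F$.

Now let $z\in Z(F)$ have prime order $p$, and let $q$ be the largest power of $p$ dividing $|F|$. Adjoin to $F$ a central element $\gamma$ with $\gamma^q=z$. The resulting group is an extension of $\mathbb Z/q$ by $F$. For each $f\in F$ we have $(f\gamma)^q=f^qz\ne1$, because the order of $f^q$ is prime to $p$. Hence the extension does not split. ∎
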